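\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{define}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\begin{document}
\title{\bf Global Entropy Solutions and Geostrophic Adjustment of Fronts
for the Rotating Shallow Water Equations with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rotating layer of fluid released from an unbalanced state is expected to shed
waves and settle to the geostrophic state with the same potential vorticity.
Waves of finite amplitude can break and the layer can dry, so the evidence for
this has been linear, asymptotic or numerical. We prove it for fronts of the
one-dimensional rotating shallow water equations: if the geostrophic depth is
monotone and not constant, every entropy solution with bounded data of finite
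excess energy converges locally to the geostrophic state. There is no smallness
assumption, and dam breaks with any ratio of positive depths are included.
First, a maximum principle for the Riemann invariants, corrected by a primitive
of the energy, gives bounds independent of time. Second, we show that a bounded
solution which exists for all real times and dissipates no energy is Lipschitz
continuous and has no dry point. Third, we deduce that the energy dissipation
controls the defect which shocks and dry zones cause in the velocity equation.
Finally, the balance of pseudomomentum gives the convergence.
\end{abstract}
Key Words: Rotating shallow water; Geostrophic adjustment; Entropy solution;
Vacuum; Kinetic formulation; Large time behavior

\section{Introduction}
We consider the large time behavior of the rotating shallow water equations
\begin{equation}\label{1.1}
\left\{\begin{array}{l}
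h_t+(hu)_x=0,\\[2pt]
(hu)_t+(hu^2+\frac12h^2)_x=hv,\\[2pt]
(hv)_t+(huv)_x=-hu
\end{array}\right.
\end{equation}
for $x\in\R$, $t>0$. Here $h\ge0$ is the depth, $u$ and $v$ are the velocities
across and along the front, and gravity and the Coriolis parameter are scaled to
one. The initial data satisfy
\begin{equation}\label{1.2}
h_0,u_0\in L^\infty(\R),\quad h_0\ge0,\quad
v_0(x)+x=M\Big(\int_0^xh_0\,dy\Big),
\end{equation}
where $M$ is Lipschitz and $0<q_*\le q:=M'\le q^*$. This says that the potential
vorticity $(1+v_0')/h_0$ lies between two positive constants. Define the mass
coordinate $a$ by $a_x=h$, $a_t=-hu$, $a(x,0)=\int_0^xh_0\,dy$. The third
equation in (\ref{1.1}) transports $v+x$ with the fluid, and is solved by
\begin{equation}\label{1.3}
v=M(a)-x .
\end{equation}

A steady state with $u=0$ is in geostrophic balance, $v=h_x$. If it has the same
function $M$, then its depth $H$, velocity $V$ and particle position $X$, as
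functions of $a$, satisfy
\begin{equation}\label{1.4}
\big(\tfrac12H^2\big)''=q-\frac1H,\qquad V=HH',\qquad X=M-V,\qquad X'=\frac1H .
\end{equation}
The constants $1/q^*$ and $1/q_*$ are a subsolution and a supersolution of the
first equation. By the comparison principle it has exactly one solution between
them, and $V$ is bounded. We write $\bar h=H\circ X^{-1}$ and
$\bar v=V\circ X^{-1}$.

The adjustment problem, which goes back to Rossby \cite{Ro}, asks whether the
solution approaches $(\bar h,0,\bar v)$ as $t\to\infty$. Gill \cite{Gi} solved
the linearized problem for a step in the depth. For the nonlinear equations,
Zeitlin, Medvedev and Plougonven \cite{ZMP} proved existence and uniqueness of
the adjusted state, and studied the relaxation by perturbation methods. The
computations in \cite{KP,BLZ} show both the adjustment and the formation of
shocks. Cheng, Qu and Xie \cite{CQX} proved that singularities form from data of
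arbitrarily small energy, and that small smooth data with constant potential
vorticity give global classical solutions. We know of no earlier proof that a
front adjusts after shocks have formed.

There are two main difficulties. First, (\ref{1.1}) has no damping, and the
Coriolis force destroys the invariant regions of the Riemann invariants
\begin{equation}\label{1.5}
z=u-2\sqrt h,\qquad w=u+2\sqrt h .
\end{equation}
Second, the quantity which detects the radiation of waves is the pseudomomentum
(see \cite{AM}), and its balance law contains the distribution
\begin{equation}\label{1.6}
\Pi=u_t+\big(\tfrac12u^2+h\big)_x-v .
\end{equation}
This vanishes for smooth solutions with $h>0$. On a shock, $|\Pi|$ is the energy
loss divided by the mass flux, which is small near a dry zone. No positive lower
bound on $h$ is available for large entropy solutions.

To deal with both difficulties we use the displacement
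$\phi=x-X(a)=V(a)-v$ and the excess energy
\begin{equation}\label{1.7}
\eta=\tfrac12\big(hu^2+h\phi^2+(h-H(a))^2\big),\qquad E_0=\int_\R\eta(x,0)\,dx .
\end{equation}

\begin{theorem}
Assume (\ref{1.2}) and $E_0<\infty$. Then a global entropy solution exists. Every
entropy solution satisfies, for all $t\ge0$,
\begin{equation}\label{1.8}
\int_\R\eta(x,t)\,dx\le E_0,\qquad 0\le h\le C,\quad |u|\le C,\quad |v|\le C,
\end{equation}
where $C$ depends only on the data.
\end{theorem}

\begin{define}
A triple $(h,u,v)$ is an entropy solution if $h\ge0$ and $u$ are bounded on each
strip $0\le t\le T$, (\ref{1.3}) holds, and
$\chi=\frac1{2\pi}\big(4h-(\xi-u)^2\big)_+^{1/2}$ is a weak solution of
\begin{equation}\label{1.9}
\chi_t+\Big(\frac{\xi+u}2\chi\Big)_x+v\chi_\xi=-m_{\xi\xi}
\end{equation}
with the initial value given by $(h_0,u_0)$. Here $m(x,t,\xi)\ge0$ is a locally
finite measure whose support is bounded in $\xi$ on each strip.
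\end{define}
This is the kinetic form \cite{LPT} of the inequalities for all convex weak
entropies. The moments of order $0$ and $1$ are the first two equations in
(\ref{1.1}). We put $u=0$ where $h=0$, and take $(h,hu)$ weakly continuous in $t$.

The next theorem says that shocks and dry zones disappear in the limit
$t\to\infty$, for any profile $q$. The third theorem is the adjustment of fronts.

\begin{theorem}
Let $(h,u,v)$ be any entropy solution as in Theorem 1. If $x_k\in\R$ and
$t_k\to\infty$, then a subsequence of $(h,u,v)(x_k+\cdot,t_k+\cdot)$ converges in
$L^1_{loc}(\R^2)$ to a Lipschitz solution of (\ref{1.1}) on $\R^2$ whose depth
has a positive lower bound. Moreover, there are $T_0$ and $C_0$, depending on the
solution, such that
\begin{equation}\label{1.10}
|\langle\Pi,\varphi\rangle|\le C_0\|\varphi\|_{W^{1,\infty}}
\quad\mbox{for all }\varphi\in C_c^1(\R\times(T_0,\infty)).
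\end{equation}
\end{theorem}

\begin{theorem}
Assume (\ref{1.2}) and $E_0<\infty$, and let $H$ be monotone and not constant.
Then every entropy solution satisfies, for every $L>0$,
\begin{equation}\label{1.11}
\lim_{t\to\infty}\Big\{\int_{-L}^L\big((h-\bar h)^2+hu^2\big)(x,t)\,dx
+\sup_{|x|\le L}|v(x,t)-\bar v(x)|\Big\}=0 .
\end{equation}
\end{theorem}

{\bf Remark 1.} The hypothesis on $H$ means that the balanced jet $\bar v$ is not
zero and does not change direction. It holds whenever $q$ is monotone and not
constant, by the maximum principle for $V''-H^{-3}V=q'$. For the dam break
$u_0=v_0=0$, $h_0=h_\pm>0$ on $\pm x>0$, we have $q=1/h_\pm$ on $\pm a>0$. Then
$H-h_\pm$ and $V$ decay exponentially, so $E_0<\infty$. Thus Theorem 3 solves the
nonlinear form of Gill's problem for all $h_+\ne h_-$.

{\bf Remark 2.} Theorem 3 gives no rate, and the convergence is local because
waves may carry energy to infinity. If $H$ is constant or not monotone, as for
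Rossby's isolated jet, we prove only Theorems 1 and 2.

\section{Proof of Theorem 1}
We use two results on the system without rotation, which is isentropic gas
dynamics with $\gamma=2$ \cite{LPS,LPT}. The first is that for bounded data
(\ref{1.9}) with $v=0$ has a global solution, for which
$\||u|+2\sqrt h\|_\infty$ does not exceed its initial value. The second, combined
with Murat's lemma \cite{Mu}, is the following.

\begin{lemma}
Let $(h_k,u_k)$ be locally uniformly bounded. Suppose that, for each smooth
$\psi$, the sequence
$\partial_t\int\psi\chi_k\,d\xi+\partial_x\int\psi\frac{\xi+u_k}2\chi_k\,d\xi$
is locally bounded in the space of measures. Then a subsequence of
$(h_k,h_ku_k)$ converges almost everywhere.
\end{lemma}

{\bf Proof of Theorem 1.} From now on $H$ and $V$ are evaluated at $a(x,t)$.
We have
\begin{equation}\label{2.1}
\phi_x=1-h/H,\qquad \phi_t+u\phi_x=u .
\end{equation}
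Suppose that $\int\eta\,dx\le E_0$ at some time. Then $\|\phi_x\|_2\le C$, the
set $\{h<1/(2q^*)\}$ has measure at most $C$, and the integral of $\phi^2$ over
its complement is at most $C$. So each point is within distance $C$ of a point
where $|\phi|\le C$, and
\begin{equation}\label{2.2}
\|\phi\|_\infty+\|\phi\|_2+\|v\|_\infty\le C .
\end{equation}
In particular $v_0$ is bounded.

First, we construct a solution by fractional steps. Given the state at $t_n$,
solve the system without rotation. Choose a Lebesgue point
$t_{n+1}\in(t_n+\tau,t_n+2\tau)$ of $t\mapsto(h,hu)\in L^1_{loc}$. At that time
replace $u$ by $u+(t_{n+1}-t_n)v$, with $v$ given by (\ref{1.3}). Let $N(t)$ be
the supremum of $|u|+2\sqrt h$ up to time $t$, and let $\Lambda=\int_0^tN$.
Since $|a_t|\le Na_x$, the value $a(x,t)$ lies between $a(x\pm\Lambda,0)$. Hence
$|v|\le\|v_0\|_\infty+\Lambda$ and
$N(t)\le N(0)+t(\|v_0\|_\infty+\Lambda)$. By Gronwall's inequality, $N$ is
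locally bounded uniformly in $\tau$.

The steps add locally bounded measures to the moments of (\ref{1.9}), and the
moment of order two then bounds $m$ locally. Thus Lemma 4 applies as
$\tau\to0$, while $a$ and $v$ converge locally uniformly. Tested with
$\varphi(x,t)\psi(\xi)$, the steps give, up to $O(\tau)$, a Riemann sum for
$t\mapsto\iint\varphi v\psi'\chi\,d\xi dx$. This function has uniformly bounded
variation. So the limit satisfies (\ref{1.9}).

Second, let $(h,u,v)$ be any entropy solution and put $\mu=\int m\,d\xi$. The
moment of order two is
\[
\big(\tfrac12hu^2+\tfrac12h^2\big)_t+\big(\tfrac12hu^3+h^2u\big)_x=huv-\mu .
\]
We also have $(hH)_t+(huH)_x=0$, $(\frac12H^2)_t=-huV$ and
$(\frac12h\phi^2)_t+(\frac12hu\phi^2)_x=hu\phi$. Since $v-V+\phi=0$, these give
\begin{equation}\label{2.3}
\eta_t+Q_x=-\mu,\qquad
Q=hu\big(\tfrac12u^2+\tfrac12\phi^2+h-H\big)=u\eta+\tfrac12u(h^2-H^2).
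\end{equation}
On a strip $0\le t\le T$ we have $|Q|\le C_T\eta$. Integration over large
trapezoids gives
\begin{equation}\label{2.4}
\int_\R\eta(x,t)\,dx\le E_0,\qquad \mu(\R\times[0,\infty))\le E_0 .
\end{equation}
The first inequality holds for every $t$ because $\eta$ is convex in $(h,hu)$.
So (\ref{2.2}) holds for all $t$.

Third, we bound $w$. Adding a primitive of the density to the Riemann invariants
gave time-independent bounds for a semiconductor model in \cite{Lu}. Following
Tsuge \cite{Ts}, we use a primitive of the energy. By
$|u|h^2\le\frac12h^{3/2}(u^2+h)$,
\[
(u+\sqrt h)\eta-Q\ge\tfrac14h^{3/2}(u^2+h)-Hh^{3/2}+\tfrac12H^2u
\ge\tfrac12H^2w-C .
\]
Fix $N_0\ge\sup w(\cdot,0)$, depending only on the data, so that
\begin{equation}\label{2.5}
(u+\sqrt h)\eta-Q\ge\|v\|_\infty+1\quad\mbox{whenever }w\ge N_0 .
\end{equation}
Put $W=N_0+E_0-\int_x^\infty\eta\,dy$. Then $N_0\le W\le N_0+E_0$, $W_x=\eta$ and
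$W_t\ge-Q$.

Fix $T$, take $\lambda>\sup_{t\le T}\eta$, and let $\psi'(s)=(e^{\lambda s}-1)_+$,
$\psi(0)=0$. We test (\ref{1.9}) with the convex function $\psi(\xi-W)$, after
mollifying $\psi$ and $W$ (forward in time). In the limit,
$G=\int\psi(\xi-W)\chi\,d\xi$ has zero initial value and satisfies
\begin{equation}\label{2.6}
G_t+\tilde G_x\le\int\psi'(\xi-W)
\Big(v+Q-(u+\sqrt h)\eta+\frac{w-\xi}2\,\eta\Big)\chi\,d\xi ,
\end{equation}
where $|\tilde G|\le C_TG$. The integral vanishes unless $w>W$. As a function of
$\sigma=w-\xi>0$, the weight $\psi'(\xi-W)\chi$ is $\sqrt\sigma e^{-\lambda\sigma}$
times a nonincreasing function. The mean of $\sigma$ for this weight is therefore
at most $3/(2\lambda)$. By (\ref{2.5}), the right side of (\ref{2.6}) is not
positive. Gronwall's inequality for $\int e^{-|x|}G\,dx$ gives $G=0$, so
$w\le N_0+E_0$. The reflection $(x,u,v,a)\to(-x,-u,-v,-a)$ gives the lower bound
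for $z$. This proves Theorem 1.

\section{Proof of Theorem 2}
We call $I=[z,w]$ the band at $(x,t)$; it carries $\chi$. We first derive a
kinetic equation outside the band. Let
\[
s=\xi-u,\qquad R={\rm sgn}(s)\,(s^2-4h)_+^{1/2},\qquad g=R_\xi ,
\]
so that $g=0$ inside $I$ and $g\ge1$ outside $I$. For the Hilbert transform
${\cal T}f(\xi)={\rm p.v.}\int f(\xi')(\xi-\xi')^{-1}d\xi'$, the classical formula
for the semicircle gives ${\cal T}\chi=\frac12(s-R)$. Also
${\cal T}(\xi\chi)=\xi{\cal T}\chi-h$. Applying $\cal T$ to (\ref{1.9}), we obtain
\begin{equation}\label{3.1}
R_t+\Big(\frac{\xi+u}2R\Big)_x+vR_\xi=-\Pi+2{\cal T}m_{\xi\xi}.
\end{equation}
Define $b=(\xi+u)/2$ for $\xi\in I$ and $b=\xi-2h/s$ for $\xi\notin I$. Then $b$
is continuous in $\xi$, and
\begin{equation}\label{3.2}
\tfrac12\le b_\xi\le\tfrac32,\qquad |b-\xi|\le\sqrt h,\qquad
b|_{\xi=w}=\tfrac34w+\tfrac14z .
\end{equation}
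Since $\Pi$ does not depend on $\xi$, differentiation of (\ref{3.1}) removes it:
\begin{equation}\label{3.3}
\chi_t+(b\chi)_x+v\chi_\xi=-m_{\xi\xi},\qquad
g_t+(bg)_x+vg_\xi=2{\cal T}m_{\xi\xi\xi}.
\end{equation}

The next lemma is proved by De Giorgi's iteration, which was used for
conservation laws in \cite{Si,Go}. We write $B_\rho$ for a disc in the $(x,t)$
plane and $J^\delta$ for the closed $\delta$-neighborhood of an interval $J$.

\begin{lemma}
Let (\ref{1.9}) hold over $B_1$, with $|z|,|w|,|v|\le N$ and $m$ compactly
supported in $\xi$. Let $J\subset[-N,N]$ be a closed interval and $0<\delta\le1$.
There is $\e=\e(N,\delta)>0$ with the following properties.

(a) If $|\{J^\delta\not\subset I\}\cap B_1|+\mu(B_1)\le\e$, then
$|\{J\not\subset I\}\cap B_{1/2}|\le\mu(B_1)$.

(b) If $\mu=0$, $I\cap J\ne\emptyset$ a.e.\ in $B_1$, and
$|\{I\not\subset J\}\cap B_1|\le\e$, then $I\subset J^\delta$ a.e.\ in $B_{1/2}$.
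\end{lemma}
{\bf Proof of Lemma 5.} Put $r_n=(1+2^{-n})/2$ and $\delta_n=2^{-n}\delta$. Let
$\alpha_n(x,t)$ be a cutoff supported in $B_{r_n}$ and equal to $1$ on
$B_{r_{n+1}}$.

For (a), let $f=g$ and $S_n=\{J^{\delta_n}\not\subset I\}\cap B_{r_n}$. Let
$\beta_n(\xi)$ be a cutoff supported in $J^{\delta_n}$ and equal to $1$ on
$J^{3\delta_n/4}$. For (b), let $f=\chi$ and
$S_n=\{I\not\subset J^{\delta-\delta_n}\}\cap B_{r_n}$. Let $\beta_n$ vanish on
$J^{\delta-\delta_n}$ and equal $1$ outside $J^{\delta-3\delta_n/4}$.

In both cases $F=\alpha_n\beta_nf$ vanishes for $(x,t)\notin S_n$. For
$(x,t)\in S_{n+1}$ we have $F\ge c\delta_n$ on a $\xi$-interval of length
$\delta_n/8$. Let $\varrho_i=\int\xi^iF\,d\xi$ and $j_i=\int\xi^ibF\,d\xi$ for
$i=0,1$. By (\ref{3.3}), the measures $\nu_i=\partial_t\varrho_i+\partial_xj_i$
have mass at most $C^{n+1}(|S_n|+\mu(B_1))$. Differentiating
$\iint_{x<y}\varrho_0(x,t)\varrho_1(y,t)\,dxdy$ in time gives Tartar's
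inequality \cite{Ta},
\[
\iint(\varrho_0j_1-\varrho_1j_0)\,dxdt\le2\|\nu_0\|\,\|\nu_1\| .
\]
By (\ref{3.2}), the integrand is at least
$\frac14\iint(\xi-\xi')^2F(\xi)F(\xi')\,d\xi d\xi'$. Hence
\[
|S_{n+1}|\le C^{n+1}\big(|S_n|+\mu(B_1)\big)^2 .
\]
Either $|S_n|\le\mu(B_1)$ for some $n$, or $|S_{n+1}|\le4C^{n+1}|S_n|^2$ for all
$n$. In the second case $|S_n|\to0$ if $\e$ is small. The exceptional set in the
conclusion lies in every $S_n$, so Lemma 5 is proved.

\medskip
Using (a) and then (b), we obtain the following consequence.
\begin{equation}\label{3.4}
\parbox{0.82\textwidth}{If $\mu=0$ and $(h,hu)$ is sufficiently close in
$L^1(B_1)$ to a constant state of positive depth, then $(z,w)$ is as close as we
wish to that state in $L^\infty(B_{1/4})$.}
\end{equation}

By a {\it conservative flow} we mean a solution of (\ref{1.9}) for all
$(x,t)\in\R^2$ with $m=0$, where $v$ is any continuous function and $h,u,v$ are
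bounded on strips $|t|\le T$. This class is invariant under passage to a frame
$x=\gamma(t)$ with $\gamma\in C^2$. It is also invariant under the choice of new
units $\ell$ of length and $\tau$ of time, the units of $u,\sqrt h$ being
$\ell/\tau$ and that of $v$ being $\ell/\tau^2$. Let $K\subset\R^3$ be the support
of $\chi$, and $K(p)$ its section over $p=(x,t)$. The flow has {\it no gaps} if
$h$ vanishes on no open set, that is, if no $K(p)$ is empty.

For a conservative flow, (\ref{3.3}) consists of two continuity equations. Let
$f=\chi$ or $f=g$. By the superposition principle \cite[Theorem 8.2.1]{AGS}, there
is a measure on the solutions of
\begin{equation}\label{3.5}
\dot x=b(x,t,\xi),\qquad\dot\xi=v(x,t)
\end{equation}
whose marginal at almost every time is $f\,dxd\xi$. (The total mass is infinite
here. One applies the principle in the form \cite{Sm} after multiplying $f$ by a
cutoff, and lets the cutoff tend to one. No curve escapes in finite time, by
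(\ref{3.2}).) We call these curves $f$-paths, and discard null families of them
without comment. A path spends zero time in any given null set, so the chain rule
holds along it for any given locally Lipschitz function. The $\chi$-paths lie in
$K$, and their union is dense in $K$.

Two such families of curves were used in \cite{AMT} to prove a Liouville theorem
for strictly hyperbolic systems. With dry zones that theorem fails: if
$\ddot\ell=2/\ell^2$, the drop $h=\ell^{-1}(1-x^2/\ell^2)_+$, with velocity
$x\dot\ell/\ell$, is a bounded conservative flow with $v=0$. We shall prove a
Liouville theorem for flows with no gaps, and exclude gaps by means of the
rotation.

\begin{lemma}
In a conservative flow, each nonempty $K(p)$ is an interval. Its length is at most
$16\|\sqrt h\|_{L^\infty(B)}$ for every neighborhood $B$ of $p$.
\end{lemma}
{\bf Proof of Lemma 6.} Let $\xi_\pm\in K(p)$ and $\xi_-<\xi_0<\xi_+$. By a change
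of frame, take $p=0$ and $\xi_0=0$. Put $\e=\frac14\min|\xi_\pm|$. Both statements
follow if every neighborhood $B$ of $p$ contains a set of positive measure on
which $I\supset[-\e,\e]$. Suppose that some $B$ does not.

Let $\Gamma^\pm$ be the family of $\chi$-paths with $|x(0)|<\rho$ and
$|\xi(0)-\xi_\pm|<\e/2$. If $\rho$ is small, these paths stay over $B$ and satisfy
$\pm\xi\ge3\e$ for $|t|\le\rho$. On a path of $\Gamma^+$ we have $w\ge3\e$, hence
$z>-\e$, $u>\e$ and $\dot x>\e$. In the same way $u<-\e$ and $\dot x<-\e$ on
$\Gamma^-$.

For $|t|\le\rho$, let $D(x,t)$ be the measure of the paths of $\Gamma^+$ which lie
to the left of $x$ at time $t$. Then $D$ is Lipschitz, $D_x\ge0$, $D_t\le0$, and
$\nabla D=0$ a.e.\ on $\{u<0\}$. So $D$ is constant along each path of $\Gamma^-$.
By monotonicity, $D$ is constant on the rectangle whose opposite corners are the
points of this path at $t=\pm\rho$. For a path passing close to $p$, this
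rectangle is a neighborhood of $p$. This contradicts $\xi_+\in K(p)$, and Lemma 6
is proved.

\medskip
We next construct approximate first integrals of (\ref{3.5}). Let $f=\chi+g$, and
let $\omega_r$, $0<r\le1$, be a standard mollifier in $\xi$ supported in $[-r,r]$.
By (\ref{3.3}), there is a locally Lipschitz function $y_r(x,t,\xi)$ with
$y_r(0,0,\xi)=0$ and
\begin{equation}\label{3.6}
\partial_xy_r=f*\omega_r,\qquad
\partial_ty_r=-(bf)*\omega_r-\int_0^xv\,(f*\omega_r')\,dx' .
\end{equation}
We have $f*\omega_r\ge c_r>0$, with $c_r$ independent of the flow, because
$f\ge1$ outside $I$ and $f\ge{\rm dist}(\xi,\partial I)/2\pi$ inside $I$.

Suppose that $h\le N$ and $|v|\le\e\le1$ on a rectangle $|x|\le N_1$,
$|t|\le N_2$, where $N_1,N_2\le N$. Since $R$ is H\"older continuous in $\xi$ with
exponent $1/2$, we have $f*\omega_r\le C_Nr^{-1/2}$ there. By (\ref{3.2}),
$|b\,(f*\omega_r)-(bf)*\omega_r|\le\frac32r\,f*\omega_r$. Thus, along $\chi$-paths
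and $g$-paths over this rectangle with $|\xi|\le N$,
\begin{equation}\label{3.7}
\Big|\frac d{dt}y_r\Big|\le C_N\sqrt r+C_{N,r}\,\e .
\end{equation}

\begin{lemma}
Let $(h_k,u_k,v_k)$ be conservative flows with no gaps, and let $v_k\to0$ locally
uniformly. Suppose that for each $T$ we have $|\xi|\le C_T(1+|x|)$ on
$K_k\cap\{|t|\le T\}$. Then there are a subsequence and constants
$h_\infty,u_\infty$ such that $h_k-h_\infty$ and $(u_k-u_\infty)1_{\{h_k>0\}}$
tend to zero in $L^\infty_{loc}(\R^2)$.
\end{lemma}
{\bf Proof of Lemma 7.} By Lemma 4 we may assume $(h_k,h_ku_k)\to(h,hu)$ a.e.
Consider the paths which meet a given compact set. On a bounded time interval they
stay in a compact set independent of $k$, and their $\xi$ changes by $o(1)$ as
$k\to\infty$.

{\it Case 1: $h\not\equiv0$.} Take as origin a Lebesgue point with $h>0$, and let
$z_0,w_0$ be the Riemann invariants there. Fix $0<\delta\le1$. By (\ref{3.4}) on a
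small disc, there is $\rho>0$ such that, for large $k$,
\begin{equation}\label{3.8}
\xi\le w_0+\delta\quad\mbox{on the part of $K_k$ over }B_\rho .
\end{equation}
Suppose that $w>w_0+9\delta$ on a subset of $\{h>0\}$ of positive measure. For
large $k$ there is then a $\chi$-path $\gamma_1$ which meets a fixed compact set at
a point with $\xi>w_0+9\delta$. There is also a $g$-path $\gamma_2$ which passes
within $1/k$ of $(0,0,w_0+3\delta)$.

We first show that the two paths reach the same position. The function
$Z(x,t)=y_\delta(x,t,w_0+6\delta)$ is strictly increasing in $x$. By (\ref{3.6}),
along either path,
\[
\dot Z=\int\omega_\delta(\xi'-w_0-6\delta)\big(b(\xi)-b(\xi')\big)f(\xi')\,d\xi'
+o(1).
\]
By (\ref{3.2}), the integral is at least $c_\delta\delta/2$ on $\gamma_1$ and at
most $-c_\delta\delta/2$ on $\gamma_2$. The values of $Z$ on the paths at $t=0$ are
bounded independently of $k$. So the paths have the same $x$ at some time in
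$[-T,T]$, where $T$ does not depend on $k$.

Next we show that $\gamma_2$ does not meet $K_k$ for $|t|\le T$. In (\ref{3.7}),
choose $r\le\delta$ small and then $k$ large, so that $y_r$ varies by at most
$\rho/4$ on $[-T,T]$ along $\gamma_2$ and along all paths which pass near it. Then
$|y_r|\le\rho/2$ on $\gamma_2$. A $\chi$-path which passes very close to
$\gamma_2$ has $\xi(0)>w_0+2\delta$, so $|x(0)|\ge\rho$ by (\ref{3.8}). For such
$\xi$ we have $\partial_xy_r\ge1$ in $B_\rho$. Hence $|y_r|\ge\rho$ on this path at
$t=0$, and $|y_r|\ge3\rho/4$ for $|t|\le T$. By continuity of $y_r$, the
$\chi$-paths cannot accumulate at a point of $\gamma_2$.

The sections of the closed set $K_k$ are nonempty intervals. So its complement is
the union of two disjoint open sets, one above $K_k$ and one below. The path
$\gamma_2$ starts above $K_k$ and therefore stays above it. But when the paths
have the same position, $\gamma_1\subset K_k$ has the larger $\xi$. This is a
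contradiction.

Thus $w\le w_0$ a.e.\ on $\{h>0\}$, and likewise $z\ge z_0$. The Lebesgue point was
arbitrary, so $(z,w)=(z_0,w_0)$ a.e.\ on $\{h>0\}$. The limit of (\ref{1.9}) now
gives $(\partial_t+\sigma\partial_x)1_{\{h>0\}}=0$ for an interval of speeds
$\sigma$. Hence the limit is constant, and (\ref{3.4}) gives locally uniform
convergence.

{\it Case 2: $h\equiv0$.} We claim that $h_k\to0$ in $L^\infty_{loc}$. Otherwise,
along a subsequence, there are bounded Lebesgue points $p_k$ with
$h_k(p_k)\ge2\delta>0$. Choose $\rho_k\le1$ so that the mean of $h_k$ over
$B_{\rho_k}(p_k)$ equals $\delta$. Case 1 applies to the flows rescaled about $p_k$
with $\ell=\tau=\rho_k$. Their depths tend to $\delta$ locally uniformly, which is
a contradiction.

By Lemma 6, the length of $K_k(p)$ now tends to zero locally uniformly. By
(\ref{3.2}), $\dot x=\xi+o(1)$ on paths. Suppose that two $\chi$-paths meet a fixed
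compact set, with values of $\xi$ which differ by at least a fixed positive
number. Then they reach the same position $p$ in bounded positive or negative
time, and $K_k(p)$ is not short. So the oscillation of $\xi$ on the part of $K_k$
over any compact set tends to zero. Lemma 7 is proved.

\begin{lemma}
Let $(h,u,v)$ be a conservative flow which is bounded on $\R^2$. Suppose that
$v=M(a)-x$, where $a_x=h$, $a_t=-hu$ and $M$ is Lipschitz. Then $h$ and $u$ are
Lipschitz on $\R^2$, and $\inf h>0$.
\end{lemma}
{\bf Proof of Lemma 8.} {\it Step 1: the restoring force.} Since $v$ is bounded,
$a\to\pm\infty$ as $x\to\pm\infty$. Fix $a_0$ and let $d(t)$ be the length of the
interval $\{a(\cdot,t)=a_0\}$. Its endpoints are Lipschitz in $t$, because
$|a_t|\le Ca_x$. Put $h^\pm=h1_{\{\pm(a-a_0)>0\}}$. We say that the flow
{\it splits} at $a_0$ on a time interval if $(h^+,u)$ and $(h^-,u)$ each satisfy
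the first two equations of (\ref{1.1}) there.

Suppose that it does. Let $\theta(a)=2\kappa^{-2}(\kappa-|a-a_0|)_+$, so that
$\int\theta h^\pm dx=1$, and let $x_\kappa^\pm=\int x\,\theta h^\pm dx$. Then
\[
\ddot x_\kappa^\pm=\int\theta h^\pm M(a)\,dx-x_\kappa^\pm
+\frac12\int\theta'(a)(h^\pm)^3dx .
\]
The last term is nonpositive for $h^+$ and nonnegative for $h^-$. Therefore
$d_\kappa=x_\kappa^+-x_\kappa^-\ge0$ and its limit $d$ as $\kappa\to0$ satisfy
\begin{equation}\label{3.9}
\ddot d_\kappa+d_\kappa\le C\kappa,\qquad\ddot d+d\le0 .
\end{equation}

{\it Step 2: there are no gaps.} Otherwise $d\not\equiv0$ for some $a_0$. While
$d>0$, the flow splits at $a_0$. By (\ref{3.9}), a component of $\{d>0\}$ has a
finite right end $t_0$. By concavity, $d(t_0-\tau)\ge2\delta\tau$ for some
$\delta>0$ and all small $\tau>0$. We shall show that the flow splits on
$(t_0-\tau,t_0+\tau)$ if $\tau$ is small. Then $d\ge0$ is concave on this interval
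and vanishes at its midpoint, which is a contradiction.

Rescale with $\ell=\tau$ about the center of the gap at time $t_0-\tau$. Now
$|v|\le C\tau$, and the gap contains $(-\delta,\delta)$ at $t=0$. In the gap
$\partial_xy_r=1$. So at $t=0$ each $\chi$-path has either $x\ge\delta$ and
$y_r\ge\delta$, or $x\le-\delta$ and $y_r\le-\delta$. Let $K^+$ and $K^-$ be the
closures of the unions of these two families, for $0\le t\le2$. The speeds are
bounded, so $K^+$ and $K^-$ can meet only in a fixed compact set. In (\ref{3.7}),
choose $r$ and then $\tau$ small. On this compact set we get $\pm y_r\ge\delta/2$
on $K^\pm$. Hence $K^+\cap K^-=\emptyset$.

A band is connected, so almost every band with $h>0$ lies in just one of $K^\pm$.
This gives $h=\tilde h^++\tilde h^-$ with $\tilde h^+\tilde h^-=0$, where each
$(\tilde h^\pm,u)$ solves (\ref{1.9}) with $m=0$. Put
\[
a^+=\int_{-\infty}^x\tilde h^+dy\ge0,\qquad a^-=-\int_x^\infty\tilde h^-dy\le0 .
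\]
Then $a-a_0=a^++a^-$ and $a^\pm_t+ua^\pm_x=0$. The nonnegative functions
$a^+\tilde h^-$ and $-a^-\tilde h^+$ solve the continuity equation and vanish
initially. So they vanish, and $\tilde h^\pm=h^\pm$. This is the required splitting.

{\it Step 3: continuity.} Apply Lemma 7 to the rescalings about arbitrary points
$p_k$ with $\ell=\tau\to0$. It shows that $h$ is uniformly continuous on $\R^2$,
and that $u$ is uniformly continuous on the dense set $\{h>0\}$. In the rest of
this proof we extend $u$ by continuity. Then $b$ is continuous,
\[
K=\{z\le\xi\le w\},\qquad{\rm supp}\,g=\{\xi\le z\}\cup\{\xi\ge w\}.
\]
Taking limits of paths, we see that through each point of either set there passes
a $C^1$ solution of (\ref{3.5}) which stays in that set.

{\it Step 4: the Lipschitz bound in $x$.} Let $A(\ell)$ be the supremum of
$|w(x,t)-w(x',t)|$ and $|z(x,t)-z(x',t)|$ over all $t$ and $|x-x'|\le\ell$. Suppose
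that $\tau=\ell/A(\ell)\to0$ along a sequence. Put $A=A(\ell)$ and $\e=1/30$.
After reflections of $x$ and $t$, there are $t_1$ and $x_1<x_2\le x_1+\ell$ with
$w(x_1,t_1)-w(x_2,t_1)\ge(1-\e)A$.

Let $(x_i(t),\xi_i(t))$ solve (\ref{3.5}) with the value $(x_i,w(x_i,t_1))$ at
$t_1$, staying in $K$ for $i=1$ and in ${\rm supp}\,g$ for $i=2$. Write $w_i,z_i$
for the values at $(x_i(t),t)$. Consider $t_1\le t\le t_1+3\tau$, as long as
$0\le x_2-x_1\le\ell$ and the second curve has met no zero of $h$. Then
$w_1\ge\xi_1$ and $w_2\le\xi_2$. Since $v$ is Lipschitz and $\ell\tau=A\tau^2$, we
have for small $\tau$
\[
A\ge w_1-w_2\ge\xi_1-\xi_2\ge(1-2\e)A .
\]
In particular $(w_1-\xi_1)+(\xi_2-w_2)\le2\e A$. By (\ref{3.2}),
\[
\dot x_1-\dot x_2\ge\tfrac34(1-2\e)A-\tfrac14A-3\e A>\tfrac13A .
\]
The positions would thus coincide before the time $t_1+3\tau$, which is impossible
as $w_1>w_2$. So the second curve first meets a zero $p$ of $h$, and at that time
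$w_1-w_2\ge A/2$ and $|x_1-x_2|\le\ell$.

Pass to the frame $\ddot\gamma=v(\gamma,t)$ which goes through $p$ with velocity
$u(p)$, and rescale about $p$ with the units $\ell$ and $\tau$. The new flows
satisfy $|v|\le C\tau^2|x|$ and $z(0,0)=w(0,0)=0$, and
\[
\max(|z|,|w|)(x,t)\le n(t)+1+|x|,\qquad n(t):=\max(|z|,|w|)(0,t).
\]
Follow a solution of (\ref{3.5}) in $K$ from $(0,t,\xi)$, where $|\xi|=n(t)$, to
time $0$. For $|t|\le T$ it satisfies $|x|\le C_T(1+|\int_0^tn|)$. At time $0$ it
has $|\xi|\le1+|x|$. Hence $n(t)\le C_T(1+|\int_0^tn|)$, and $n$ is locally
bounded, uniformly along the sequence. By Lemma 7, a subsequence of $w$ tends to a
constant locally uniformly. But $w(0,0)=0$, while $w\ge1/2$ at some point of
$[-1,1]\times\{0\}$. This contradiction shows that $z$ and $w$ are uniformly
Lipschitz in $x$.

{\it Step 5: positivity.} The flow of $u$ is now bi-Lipschitz. If $h$ has a zero,
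it vanishes along the whole particle path through that point, and hence on a level
set $\{a=a_0\}$. Multiply the first two equations of (\ref{1.1}) by a Lipschitz
function $\Theta(a)$ which changes monotonically from $0$ to $1$ within distance
$\kappa$ of $a_0$. The only error term is $\frac12\Theta'(a)h^3$. Its norm in
$L^1(dx)$ is at most $\sup_{|a-a_0|\le\kappa}h^2$, which tends to zero with
$\kappa$, locally uniformly in $t$. So the flow splits at $a_0$ for all times.

Multiplying (\ref{3.9}) by $\sin t$ and integrating over $(0,\pi)$, we get
$d_\kappa(0)+d_\kappa(\pi)\le2C\kappa$. On the other hand,
\[
d_\kappa(0)\ge\frac{\kappa}{3\sup\{h(x,0):|a(x,0)-a_0|\le\kappa\}} .
\]
These are incompatible for small $\kappa$, so $h>0$ everywhere. If $\inf h=0$, a
locally uniform limit of translates would satisfy the hypotheses of the lemma and
have a zero. Thus $\inf h>0$, and the equations give the Lipschitz bound in $t$.
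Lemma 8 is proved.

\medskip
{\bf Proof of Theorem 2.} The translates by $(x_k,t_k)$ are uniformly bounded by
Theorem 1. Their dissipation tends to zero on compact sets by (\ref{2.4}). They
satisfy (\ref{1.3}) with the mass coordinate $a-a(x_k,t_k)$ and the function
$M_k=M(a(x_k,t_k)+\cdot)-x_k$. The $M_k$ are uniformly Lipschitz, and
$M_k(0)=v(x_k,t_k)$ is bounded. By Lemma 4 and the Arzel\`a--Ascoli theorem, a
subsequence converges to a flow to which Lemma 8 applies. This proves the first
assertion.

We claim that there is an integer $k\ge2$ such that
\begin{equation}\label{3.10}
|\langle\Pi,\varphi\rangle|\le k\|\varphi\|_{W^{1,\infty}}\,\mu(B_1(p))
\end{equation}
whenever $p=(x,t)$, $t\ge k$ and $\varphi\in C_c^1(B_{1/k}(p))$. Suppose that this
fails for every $k$, at points $p_k$. A subsequence of the translates by $p_k$
converges to a continuous limit with positive depth. So there are
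$\rho,\delta\in(0,1]$ and an interval $J$ of positive length such that the band of
the limit contains $J^{2\delta}$ throughout $B_\rho$. For large $k$, Lemma 5(a),
rescaled to $B_\rho(p_k)$, gives
\[
|\{J\not\subset I\}\cap B_{\rho/2}(p_k)|\le\mu(B_1(p_k)).
\]
Test (\ref{3.1}) with $\varphi(x,t)\omega(\xi)$, where $\omega$ is smooth,
supported in $J$, and has integral $1$. We have $R=0$ on $J$ wherever $J\subset I$,
and ${\cal T}\omega''$ is bounded. This gives (\ref{3.10}) at $p_k$ with a constant
independent of $k$, a contradiction.

Finally, take a periodic partition of unity subordinate to discs of radius $1/k$.
The concentric unit discs have bounded overlap. Summing (\ref{3.10}) and using
(\ref{2.4}), we obtain (\ref{1.10}) with $T_0=k+1$. This proves Theorem 2.

\section{Proof of Theorem 3}
Since $a_t+ua_x=0$, the momentum equation gives
\[
\Big(\frac{hu}H\Big)_t+\Big(\frac{hu^2}H+\frac{h^2}{2H}\Big)_x
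=\frac{hv}H-\frac{H'h^3}{2H^2}.
\]
We subtract (\ref{1.6}) and add $(H/2)_x=H'h/2$. By (\ref{2.1}), $v=V-\phi$ and
$V=HH'$, we have $(h/H-1)v=(\phi^2/2)_x+(h-H)H'$. The result is the balance of
pseudomomentum,
\begin{equation}\label{4.1}
{\cal P}_t+{\cal F}_x=-\frac{H'}{2H^2}(h-H)^2(h+2H)-\Pi ,
\end{equation}
where
\[
{\cal P}=\frac{u(h-H)}H,\qquad
{\cal F}=\Big(\frac hH-\frac12\Big)u^2+\frac{(h-H)^2}{2H}-\frac{\phi^2}2 .
\]
We have $u^2\le C\eta$. This is clear where $h\ge H/2$, and elsewhere $\eta$ is
bounded below while $u$ is bounded. By (\ref{2.2}) and (\ref{2.4}), $\cal P$ and
$\cal F$ are bounded in $L^1(dx)$ uniformly in time.

Test (\ref{4.1}) with a product of cutoffs in $x$ and in $t>T_0$, with derivatives
bounded by $1$. Let the cutoff in $x$ tend to one, and then let the length of the
time interval tend to infinity. Since $H'$ has one sign, (\ref{1.10}) gives
\begin{equation}\label{4.2}
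\int_0^\infty\!\!\int_\R|H'(a)|\,(h-H)^2\,dxdt<\infty .
\end{equation}

Let $t_k\to\infty$. As $\phi$ is bounded, $a(x,t_k+t)$ is locally bounded. By
Theorem 2, a subsequence of the time translates converges to a Lipschitz solution
with $\inf h>0$, and $a$ and $\phi$ converge locally uniformly. We denote the limit
by the same letters. By (\ref{4.2}), it satisfies $H'(a)(h-H)=0$. By (\ref{2.2}),
$\phi(\cdot,t)\in L^2(\R)$ for every $t$.

For the limit, $(x,t)\mapsto(a,t)$ is bi-Lipschitz. In the variables $(a,t)$,
\[
\phi_t=u,\qquad\phi_a=\frac1h-\frac1H,\qquad u_t+\tfrac12(h^2-H^2)_a=-\phi .
\]
Thus $\phi\in C^{1,1}$ solves
\begin{equation}\label{4.3}
\phi_{tt}-(c^2\phi_a)_a+\phi=0,\qquad c^2=\tfrac12hH(h+H),
\end{equation}
where $c$ is Lipschitz and lies between two positive constants. Since $H$ is not
constant, $H'\ne0$ on some interval of $a$. There $h=H$, so $\phi=\phi_0(t)$ with
$\phi_0''+\phi_0=0$. The function $\phi-\phi_0$ then solves the linear equation
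(\ref{4.3}) on $\R^2$, and vanishes for all $t$ on that interval. Equation
(\ref{4.3}) is also hyperbolic with $a$ as the evolution variable. The energy
estimate in that direction gives $\phi\equiv\phi_0(t)$. Since
$\phi(\cdot,t)\in L^2$, we conclude that $\phi=0$, $u=0$ and $h=H$.

The sequence $t_k$ was arbitrary. So, for the original solution,
$\phi(\cdot,t)\to0$ locally uniformly and $\eta(\cdot,t+\cdot)\to0$ in
$L^1_{loc}(\R^2)$. By (\ref{2.3}) and $|Q|\le C\eta$,
\[
\int_{-L}^L\eta(x,t)\,dx\le\int_{t-1}^t\int_{-L-C}^{L+C}\eta(x,s)\,dxds
\longrightarrow0 .
\]
Also $a=X^{-1}(x-\phi)$, so $H(a)\to\bar h$ and $v=V(a)-\phi\to\bar v$ locally
uniformly. This gives (\ref{1.11}), and Theorem 3 is proved.

\end{document}
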